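\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{\hfill$\Box$\bigskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\ord}{\operatorname{ord}}

\title{A Deligne--Simpson theorem for arbitrary irregular classes in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which matrices occur as the monodromy of a linear differential
system with prescribed exponential factors at an irregular singular point,
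with no restriction on ramification, slopes or multiplicities. The answer
depends only on the sheet of the matrix and is given by a finite, recursive
list of inequalities. This solves the Deligne--Simpson problem for toral
connections for $GL_n$ and $SL_n$. We deduce that the conjecture of
Kamgarpour and Whitbread, according to which a toral irregular class has a
least unipotent monodromy, holds for $SL_n$ if and only if $n\leq 5$, and
that the number of minimal unipotent monodromies is unbounded.
\end{abstract}

\section{Introduction}

In \cite{KLMNS}, Kulkarni, Livesay, Matherne, Nguyen and Sage considered
connections of rank $n$ on $\PP^1\setminus\{0,\infty\}$ which are regular
singular at one puncture and have slope $d/n$, with $d$ prime to $n$, at the
other. Apart from the determinant, the only constraint at the regular point
is that no eigenvalue has more than $d$ Jordan blocks. This is an instance of
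the Deligne--Simpson problem, which asks when a connection with given local
data exists. For regular singularities, and for unramified irregular ones,
the problem is governed by root systems of quivers \cite{CB,hiroe}, and rigid
irreducible connections are produced by the algorithm in \cite{arinkin}.
Much less is known for ramified singularities in general. The result of
\cite{KLMNS} was extended to isoclinic connections, i.e., those with regular
semisimple leading term, by Jakob and Yun \cite{JY} for classical groups and
by Kamgarpour and Whitbread \cite{KW} for exceptional groups. In all these
cases the unipotent classes that occur are those lying above a single one.
In \cite[\S 2.3]{KW} the problem is posed for the larger family of toral
irregular classes: given such a class $A$ and a conjugacy class $C$, decide
whether there is a connection with irregular class $A$ at one puncture and a
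regular singularity with monodromy in $C$ at the other. It is conjectured in
\cite[\S 2.4]{KW} that the unipotent solutions are again the classes lying
above a single one.

We solve this problem for $GL_n$ and $SL_n$, for every irregular class, toral
or not, and every conjugacy class (Theorem \ref{thm:main}). The solution
consists of a quadratic inequality and of one piecewise linear inequality for
each truncation of an exponential factor. As in Horn's problem, the terms in
these inequalities are indexed by solutions in smaller rank. Following
\cite{KW}, we do not prescribe the formal monodromy and we do not require
irreducibility. When the exponential factors form a single Galois orbit these
two points make no difference (Remark \ref{rem:circle}). We do not treat
groups of other types.

Our starting point is the idea, used by Carnovale and Esposito \cite{CE} for
spherical classes, that a whole sheet of conjugacy classes can be studied on
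one slice lying in a Bruhat double coset. Stokes data place the monodromy in a
union of such cosets. We replace the involutions in \cite{CE} by elements of
minimal length, as in \cite{lusztig}, and we use slices of block companion
matrices to show that the set of monodromies is a union of sheets.
Intersections of conjugacy classes of $GL_n$ with Bruhat cells were studied in
\cite{EG}; we prove the statement we need in Section \ref{sec:bruhat}. It is
then enough to realize one semisimple class in each sheet, and its eigenvalues
are at our disposal. This freedom allows us to pass to a classical limit, where
a differential operator becomes a curve on a rational surface with an effective
anticanonical divisor. The dictionary between singular differential equations
and such surfaces is not new, see \cite{KS} and especially the work of Rains
\cite{rains1,rains2}, which includes algorithms for deciding whether a divisor
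class contains an integral curve. What we prove with it, in Sections
\ref{sec:curves} and \ref{sec:criterion}, is the exact existence criterion.

In Section \ref{sec:unipotent} we apply the criterion to unipotent classes and
we obtain our second main result: the conjecture in \cite{KW} is false for
$SL_n$ whenever $n\geq6$. The smallest counterexample has the two minimal
Jordan types $(3,3)$ and $(4,1,1)$. A braid with two minimal unipotent classes
was found by computer in \cite[Appendix]{KW}, in type $F_4$, but it is not
attached there to an irregular class.

\section{Notation}

Let $G=GL_n(\C)$, let $B$ be the subgroup of upper triangular matrices and let
$W=S_n$, with length function $\ell$. Partitions are ordered by dominance and
$\lambda^*$ is the transpose of $\lambda$. For $g\in G$, we denote by
$\lambda(g)$ the partition given by the degrees of the invariant factors of
$g$. The fibers of $\lambda$ are the sheets of $G$. If $g$ is unipotent then
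$\lambda(g)$ is its Jordan type, and if $g$ is semisimple then $\lambda(g)^*$
lists the multiplicities of its eigenvalues. We set
$\Omega_\mu:=\{g\in G~|~\lambda(g)\geq\mu\}$.

The irregular singularity is placed at $z=\infty$. Let $K=\C((z^{-1}))$, let
$\overline K$ be the field of Puiseux series in $z^{-1}$, and let $\deg$ be the
degree in $z$. An \emph{exponent} is a finite, possibly empty, sum
$\eta=\sum c_rz^r$ with $r\in{\mathbb Q}_{>0}$. For $x\in\overline K$, the
exponent $x^+$ is the sum of the terms of positive degree in $x$. We put
$\delta(\eta,\eta'):=\max(0,\deg(\eta-\eta'))$, an ultrametric on the set of
exponents. A \emph{circle} $I$ is a Galois orbit of exponents, and $e_I$ is its
cardinality. An \emph{irregular class} of rank $n$ is a Galois stable multiset
$A$ of $n$ exponents. We write $A=\sum n_II$ and $\nu(A):=\sum n_I$, and we
call $A$ \emph{toral} if $n_I\leq1$ for all $I$. Sums and products over $A$ are
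taken with multiplicities. We set
$$\Irr(A,A'):=\sum_{\eta\in A,\ \eta'\in A'}\delta(\eta,\eta').$$
A \emph{truncation} of $\eta$ is obtained by deleting all terms of degree less
than some $r>0$. Thus $0$ and $\eta$ are truncations of $\eta$. The finite set
of circles formed by truncations of elements of $A$ is denoted by $\TT(A)$.

By a connection we mean a germ of meromorphic connection at $\infty$. It has
irregular class $A$ if the exponential factors of its formal horizontal
sections are $\exp\int\eta\,dz/z$, for $\eta\in A$. Let $\Mon(A)\subset G$ be
the set of all monodromy matrices of connections with irregular class $A$.
Every germ extends to $\PP^1\setminus\{0,\infty\}$ with a regular singularity
at $0$, so the problem in \cite{KW} is to describe $\Mon(A)$. If
$\sum_{\eta\in A}\eta=0$ and the monodromy has determinant $1$, then the
determinant connection is trivial. Hence the answer for $SL_n$ is
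$\Mon(A)\cap SL_n(\C)$.

We fix $m\geq1$. A \emph{pair} $(A,a)$ consists of an irregular class of rank
$n\geq1$ and a vector $a\in{\mathbb Z}_{\geq0}^m$ with $\sum a_j=n$. It is
\emph{realizable} if, for some distinct $t_1,\ldots,t_m\in\C^*$, the set
$\Mon(A)$ contains the diagonal matrix in which $t_j$ has multiplicity $a_j$.
We write $a\cdot b=\sum a_jb_j$.

\section{Sheets, Bruhat cells and monodromy}\label{sec:bruhat}

The aim of this Section is to show that $\Mon(A)$ is a union of sheets. For
$w\in W$, let $\Omega_w$ be the set of elements of $G$ having a conjugate in
$BwB$.

Let $\mu_1,\ldots,\mu_p$ be a composition of $n$, let $\mu$ be the
corresponding partition and let $w$ be the product, in increasing order, of the
simple reflections in $S_{\mu_1}\times\cdots\times S_{\mu_p}$. We call $w$ a
\emph{block cycle} of type $\mu$. The cell $BwB$ consists of the invertible
block upper triangular matrices whose diagonal blocks are Hessenberg matrices
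with nonzero subdiagonal entries. It contains Steinberg's slice
\cite{steinberg} for the Levi subgroup $\prod GL_{\mu_i}(\C)$, whose elements
have companion matrices as diagonal blocks.

\begin{lemma}\label{lem:block}
If $w$ is a block cycle of type $\mu$, then $\Omega_w=\Omega_\mu$. This set is
open and dense in $G$.
\end{lemma}
\pf We view $\C^n$ as a $\C[x]$-module through $g$. Hessenberg matrices as
above are cyclic, and every cyclic matrix is conjugate to a companion matrix.
Hence $g\in\Omega_w$ if and only if $\C^n$ has a filtration with cyclic
quotients of dimensions $\mu_1,\ldots,\mu_p$.

Let $\lambda=\lambda(g)$. The invariant factors divide one another, so there
are monic polynomials $h_0\,|\,h_1\,|\,h_2\,|\cdots$ with $\deg h_k=k$ such
that $\C^n\simeq V_\lambda:=\bigoplus_i\C[x]/(h_{\lambda_i})$. The largest
value of $\dim\ker h(g)$, for $h\neq0$ of degree at most $k$, is
$\sum_i\min(k,\lambda_i)$, and it is attained at $h_k$. Therefore
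$g\in\Omega_\mu$ if and only if
$$\dim\ker h(g)\leq\sum_i\min(k,\mu_i)\quad
\mbox{ whenever }h\neq0\mbox{ and }\deg h\leq k\leq n.$$
This condition is open, because $h$ varies in a projective space, and it holds
for regular elements. It also holds if there is a filtration as above. Thus
$\Omega_w\subset\Omega_\mu$.

Conversely, let $\lambda\geq\mu$. By positivity of the Kostka number, $\lambda$
can be emptied by removing successive horizontal strips of sizes
$\mu_1,\ldots,\mu_p$. It is then enough to show that, if
$\lambda_1\geq\kappa_1\geq\lambda_2\geq\cdots\geq\lambda_q\geq\kappa_q\geq0$,
then $V_\kappa$ is the quotient of $V_\lambda$ by a cyclic submodule. Let
$v_1,\ldots,v_q$ be the standard generators of $V_\lambda$ and let
$v=\sum c_iv_i$, where $c_q=h_{\kappa_q}$ and
$c_i=c_{i+1}h_{\kappa_i}/h_{\lambda_{i+1}}$. We replace the generator $v_q$ by
$v'=\sum(c_i/c_q)v_i$. The relations $v=0$ and $h_{\lambda_q}v_q=0$ become
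$h_{\kappa_q}v'=0$ and $\sum_{i<q}(h_{\lambda_q}c_i/c_q)v_i=0$. The last sum is
the analogue of $v$ for $q-1$, so $V_\lambda/\C[x]v\simeq V_\kappa$ by
induction.\epf

\begin{lemma}\label{lem:reduction}
For every $w\in W$, the set $\Omega_w$ is a union of sets $\Omega_\mu$.
\end{lemma}
\pf Let $s$ be a simple reflection. Since $gh$ is conjugate to $hg$, the
multiplication rule for Bruhat cells gives $\Omega_w=\Omega_{sws}$ if
$\ell(sws)=\ell(w)$, and $\Omega_w=\Omega_{sws}\cup\Omega_{sw}$ if
$\ell(sws)=\ell(w)-2$. By \cite[Theorem 3.2.9]{GP}, steps $w\mapsto sws$ of
these two kinds lead from $w$ to an element of minimal length in its class. By
induction on $\ell(w)$ we may thus assume that $w$ has minimal length. In $S_n$
such an element is a Coxeter element of a standard parabolic subgroup, and
steps of the first kind turn it into a block cycle \cite[\S 3.1]{GP}. Lemma
\ref{lem:block} applies.\epf

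\begin{proposition}\label{prop:sheets}
Let $A$ be an irregular class. Then $\Mon(A)$ is a non-empty union of sets
$\Omega_\mu$, and $\Mon(cA)=\Mon(A)$ for every real $c>0$. In particular,
realizability does not depend on $t_1,\ldots,t_m$, and $g\in\Mon(A)$ if and
only if $(A,\lambda(g)^*)$ is realizable.
\end{proposition}
\pf By the theorem of Deligne and Malgrange \cite[Chapter IV]{malgrange2},
\cite{boalch}, connections with irregular class $A$ correspond to local systems
on the circle of directions at $\infty$ with the following structure. On each
arc between consecutive Stokes directions there is a filtration, indexed by the
exponential factors ordered by growth, whose graded pieces have the
multiplicities in $A$ as dimensions. The filtrations on adjacent arcs are split
by a common grading indexed by the exponential factors.

The last condition prescribes the relative position of two partial flags. Hence
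$g\in\Mon(A)$ if and only if there is a sequence of partial flags
${\mathcal F}_0,\ldots,{\mathcal F}_N=g{\mathcal F}_0$ whose types and
consecutive relative positions are prescribed. These data are the same for $A$
and for $cA$. If ${\mathcal F}_0$ is taken to be standard, the set of such $g$
is non-empty and it is stable under left and right multiplication by $B$. So
$\Mon(A)$ is a union of sets $\Omega_w$ and we use Lemma
\ref{lem:reduction}.\epf

All our obstructions will come from the next inequality.

\begin{lemma}\label{lem:index}
Let the connections $M$ and $M'$ realize the pairs $(A,a)$ and $(A',a')$, with
the same $t_1,\ldots,t_m$. Then
$\dim{\rm Hom}(M',M)\geq a\cdot a'-\Irr(A,A')$.
\end{lemma}
\pf The connection $(M')^\vee\otimes M$ has irregularity $\Irr(A,A')$, and its
single valued horizontal sections form a space of dimension $a\cdot a'$. By
Malgrange's index theorem \cite{malgrange1}, the meromorphic ones have
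codimension at most the irregularity in this space.\epf

\section{Spectral curves and differential operators}\label{sec:curves}

In this Section we attach a divisor to each pair, and we show that a suitable
curve in its linear system produces a connection.

Let $y_j=j\sqrt{-1}$ for $1\leq j\leq m$. Let $Y_0$ be the blow-up of
$\PP^1\times\PP^1$, with coordinates $(z,y)$, at the points $(0,y_j)$, and let
$E_j$ be the exceptional curves. We set $\omega=dz\wedge dy/z$. A \emph{model}
is a surface $Y$, obtained from $Y_0$ by blowing up points over $z=\infty$,
such that $\omega$ has a pole along each component $\Theta$ of the fiber
$z=\infty$. We denote by $F$ a general fiber of $z\colon Y\to\PP^1$, and by
$F_0$ and $\sigma$ the strict transforms of $z=0$ and $y=\infty$. A curve is
\emph{vertical} if it lies in a fiber. The form $\omega$ has no zeros on $Y$,
and its polar divisor is
$$D=F_0+2\sigma+\sum_\Theta m_\Theta\Theta\sim-K_Y,\qquad m_\Theta\geq1.$$

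Let $\Theta$ be a prime divisor over $z=\infty$ on any blow-up of $Y_0$ and let
$e_\Theta=\ord_\Theta(z^{-1})$. By the description of divisorial valuations
through Puiseux series \cite[Chapter 4]{FJ}, there are
$r_\Theta\in{\mathbb Q}$ and a finite sum $x_\Theta\in\overline K$ of terms of
degree $>r_\Theta$ such that $-\ord_\Theta/e_\Theta$ is the restriction to
$\C[z,y]$ of
$$\sum_i c_i(y-x_\Theta)^i\longmapsto\max_i\,(\deg c_i+ir_\Theta).$$
We substitute $z=u^{-R}$ and $y=x_\Theta+z^{r_\Theta}v$, with $R$ clearing all
denominators. The divisor $u=0$ lies over $\Theta$, and
$\omega=-Rz^{r_\Theta}\,du\wedge dv/u$. In a finite extension, $\ord(\omega)+1$
is multiplied by the ramification index. Hence
\begin{equation}\label{eq:order}
\ord_\Theta(\omega)+1=-e_\Theta r_\Theta.
\end{equation}
On a model we therefore have $r_\Theta\geq0$, with equality exactly when
$m_\Theta=1$. In that case $x_\Theta$ is an exponent. If $I$ is its circle, we
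write $\Theta=D_I$ and we say that $I$ \emph{lies on} $Y$.

\begin{lemma}\label{lem:model}
Any finite set of circles lies on some model.
\end{lemma}
\pf Let $Y$ be a model and $\eta$ an exponent. The data $x=\eta$, $r=0$ define
a divisorial valuation, along which $\omega$ has a simple pole by
\eqref{eq:order}. It appears as a curve after its center has been blown up
finitely many times. Suppose the center is a point $p$ at which $D$ has
multiplicity $1$. In suitable local coordinates, $\omega$ is a unit times
$t\,(ds/s)\wedge(dt/t)$, so it is regular along every divisor over $p$, a
contradiction. Hence $D$ has multiplicity at least $2$ at $p$, and the blow-up
at $p$ is again a model.\epf

For a model $Y$, an irregular class $A$ of rank $n$ and any
$a\in{\mathbb Z}^m$ we define
$$\Gamma(A,a):=n\sigma+\sum_\Theta d_\Theta(A)\Theta-\sum_ja_jE_j,$$
where
$$d_\Theta(A):=e_\Theta\sum_{\eta\in A}\max(r_\Theta,\deg(\eta-x_\Theta)).$$
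This divisor is additive in $(A,a)$. For $c\in\C$, let
$f_{A,c}=\prod_{\eta\in A}(y-\eta-c)\in\C[z,y]$. As $r_\Theta\geq0$, we have
$\ord_\Theta f_{A,c}=-d_\Theta(A)$ for every $c$. For general $c$, then,
$\Gamma(A,0)$ is equivalent to the closure of the affine curve $f_{A,c}=0$. In
particular $\Gamma(A,a)\cdot\Theta\geq0$ for all $\Theta$.

\begin{lemma}\label{lem:numbers}
Let $(A,a)$ be a pair of rank $n$ whose circles lie on $Y$, and let
$\Gamma=\Gamma(A,a)$.
\begin{enumerate}
\item We have $\Gamma\cdot F=n$, $\Gamma\cdot E_j=a_j$ and
$\Gamma\cdot D_I=n_I$ for every $I$ lying on $Y$. The degree of $\Gamma$ on the
other components of $D$ is zero. Hence $\Gamma\cdot D=\nu(A)$.
\item For every pair $(A',a')$ we have
$\Gamma\cdot\Gamma(A',a')=\Irr(A,A')-a\cdot a'$.
\item An irreducible curve $Z\not\subset D$ which meets no component of $D$
other than the $D_I$ is equivalent to $\Gamma(A',a')$, for a pair $(A',a')$
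whose circles lie on $Y$.
\end{enumerate}
\end{lemma}
\pf Let $I$ lie on $Y$ and let $\eta\in I$. In the substitution above we take
$R=e_I$. The elements of $I$ give $e_I$ distinct extensions of $\ord_{D_I}$ to
$\C(u,y)$, which has degree $e_I$ over $\C(z,y)$. So $e_{D_I}=e_I$, and $u$ and
$v=y-\eta$ are local analytic coordinates at a general point of $D_I$. The
curve $f_{I,c}=0$ has a single branch over $z=\infty$, namely $v=c$. For
general $c$ it meets $D_I$ once, transversally, and it misses $\sigma$, the
$E_j$ and the other $\Theta$. As $d_{D_I}(A')=\Irr(I,A')$ and
$F\sim F_0+\sum E_j$, statements 1 and 2 follow by additivity.

In 3 we have $Z\neq E_j$, because $E_j$ meets $F_0$. Put
$A'=\sum(Z\cdot D_I)I$ and $a'_j=Z\cdot E_j\geq0$. The curves $\sigma$,
$\Theta$, $E_j$ generate ${\rm Pic}(Y)$, and they have the same intersection
numbers with $Z$ and with $\Gamma(A',a')$. So these two divisors are
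equivalent. Finally, $Z\cdot F_0=0$ says that $\sum a'_j$ is the rank of $A'$,
which is positive since $Z\not\sim0$.\epf

We call a divisor \emph{free} if it is equivalent to an effective divisor with
no component in $D$. The next statement is close to the results in
\cite{harbourne}.

\begin{lemma}\label{lem:nef}
Let $\Gamma$ be as in Lemma \ref{lem:numbers}. If $\Gamma$ is nef, then it is
free.
\end{lemma}
\pf Assume first that $\Gamma^2>0$. Then $H^1(Y,\OO(\Gamma-D))=0$ by the
Kawamata--Viehweg theorem, so every section of $\OO_D(\Gamma)$ extends to $Y$.
The polynomial $f_{A,c}$ is a section of $\OO(\Gamma)$ near $D-F_0$, and
$\prod(y-y_j)^{a_j}$ is a section near $F_0$. The scheme $(D-F_0)\cap F_0$ has
equations $z=y^{-2}=0$, and $f_{A,c}(0,y)=(y-c)^n$. Hence the two sections agree
on this scheme when $nc=\sum a_jy_j$. They glue to a section of $\OO_D(\Gamma)$
which vanishes identically on no component of $D$.

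Assume now that $\Gamma^2=0$. As $(K_Y-\Gamma)\cdot F<0$, Riemann--Roch gives
$h^0(\Gamma)\geq1+\nu(A)/2>1$. Let $\Gamma_1$ be the moving part of $\Gamma$.
Then $0=\Gamma^2\geq\Gamma\cdot\Gamma_1\geq\Gamma_1^2\geq0$. So $\Gamma_1$ has
no base points and $\Gamma_1\sim kF'$, where $F'$ is a general fiber of a
morphism $Y\to\PP^1$ with connected fibers, and $h^0(\Gamma)=k+1$. By the Hodge
index theorem, $\Gamma$ is numerically equivalent to $k'F'$ for some $k'\geq k$.
Then $K_Y\cdot F'<0$, so $K_Y\cdot F'=-2$, and Riemann--Roch gives
$k+1\geq k'+1$. Hence the fixed part is zero and $\Gamma$ has no base
points.\epf

We now turn to differential operators. For $\hbar\in\C$, let $\DD_\hbar$ be the
space $\overline K[y]$, with coefficients written on the left, and with product
determined by $yc=cy+\hbar z\,dc/dz$. For $\hbar\neq0$ we identify $y$ with
$\hbar z\,d/dz$. Given an exponent $\eta$, we expand $P=\sum c_i(y-\eta)^i$ in
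$\DD_\hbar$ and we set $|P|_\eta:=\max\deg c_i$. Then
$|PQ|_\eta=|P|_\eta+|Q|_\eta$. Indeed, $y\mapsto y-\eta$ is an automorphism, and
for $\eta=0$ the associated graded ring is the domain $\bigoplus_rz^r\C[y]$,
with $yz^r=z^r(y+\hbar r)$.

Let $A$ have rank $n$, and put $d_\eta:=\sum_{\eta'\in A}\delta(\eta,\eta')$. We
say that $P\in\DD_\hbar$ is \emph{$A$-bounded} if $|P|_\eta\leq d_\eta$ for all
$\eta\in A$.

\begin{lemma}\label{lem:class}
Let $\hbar\neq0$ and let $P\in\DD_\hbar$ be monic of order $n$, with
coefficients in $\C[z]$. If $P$ is $A$-bounded, then the equation $P\varphi=0$
has irregular class $\hbar^{-1}A$.
\end{lemma}
\pf There is a factorization $P=(y-x_1)\cdots(y-x_n)$ over $\overline K$, and
the irregular class is $\hbar^{-1}A'$, where $A'=\{x_1^+,\ldots,x_n^+\}$
\cite[Chapter 3]{PS}. For a closed ball of exponents, call \emph{surplus} the
number of elements of $A$ in it minus the number of elements of $A'$ in it. Let
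$s_r(\eta)$ be the surplus of the ball with center $\eta$ and radius $r$. Then
$$|P|_\eta-d_\eta=\sum_{\eta'\in A'}\delta(\eta,\eta')
-\sum_{\eta'\in A}\delta(\eta,\eta')=\int_0^\infty s_r(\eta)\,dr.$$
Suppose $A'\neq A$. There is a least $r_0$ such that all balls of radius at
least $r_0$ have surplus zero, and $r_0>0$. The surpluses of the balls of a
given radius add up to zero, so some ball of radius slightly less than $r_0$ has
positive surplus. When such a ball splits into smaller ones, one of these has
positive surplus too. We thus find $\eta\in A$ with $s_r(\eta)>0$ for all
$r<r_0$. The integral is then positive, against the assumption.\epf

Let $V$ be the space of polynomials in $K[y]$ of degree less than $n$, and let
$\Lambda^\infty_\hbar\subset V$ be the subspace of those which are $A$-bounded
in $\DD_\hbar$.

\begin{lemma}\label{lem:lift}
Every $Q\in\Lambda_0^\infty$ is the value at $\hbar=0$ of a family
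$Q_\hbar\in\Lambda^\infty_\hbar$ which is polynomial in $\hbar$. Moreover, for
every $\hbar$ there is a monic $A$-bounded operator $P^\infty_\hbar$ of order
$n$ with coefficients in $K$.
\end{lemma}
\pf Let $n_\eta$ be the multiplicity of $\eta$ in $A$. By partial fractions, the
polynomials
$$Q_{\eta,i}=(y-\eta)^i\prod_{\eta'\in A,\ \eta'\neq\eta}(y-\eta'),
\qquad0\leq i<n_\eta,$$
form a basis of $V\otimes_K\overline K$. We fix an order of the factors, so that
they make sense in each $\DD_\hbar$. For every $\hbar$ we have
$|Q_{\eta,i}|_\eta=d_\eta$, and $|Q_{\eta',i}|_\eta<d_\eta$ if $\eta'\neq\eta$.
Write $Q=\sum c_{\eta,i}Q_{\eta,i}$ in $\DD_0$. If the largest degree $\gamma$
of a coefficient is attained at $\eta$, then $|Q|_\eta=\gamma+d_\eta$, so
$\gamma\leq0$. The same sum, computed in $\DD_\hbar$, is therefore $A$-bounded.
Its average under the Galois group is the required $Q_\hbar$. For
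$P_\hbar^\infty$ we take the average of $\prod_{\eta\in A}(y-\eta)$.\epf

\begin{proposition}\label{prop:quantization}
Let $(A,a)$ be a pair whose circles lie on $Y$. If $\Gamma(A,a)$ is free, then
$(A,a)$ is realizable.
\end{proposition}
\pf Take an effective divisor equivalent to $\Gamma=\Gamma(A,a)$ with no
component in $D$. By Lemma \ref{lem:numbers}, its components are equivalent to
the divisors of pairs which add up to $(A,a)$. By Proposition \ref{prop:sheets},
a sum of realizable pairs is realized by a direct sum. So we may assume that
$\Gamma\sim Z$ for an integral curve $Z\not\subset D$.

The curve $Z$ is disjoint from $\sigma$, so there is an exact sequence
$$0\to\OO_Y(-\sigma)\to\OO_Y(Z-\sigma)\to\OO_Z(Z)\to0.$$
We have $H^1(\OO_Y(-\sigma))=0$. Also, $H^1(\OO_Z(Z))$ is dual to
$H^0(\OO_Z(K_Y))$, which vanishes because $K_Y\cdot Z=-\nu(A)<0$. Hence the
direct image ${\mathcal V}$ of $\OO_Y(\Gamma-\sigma)$ on $\PP^1$ has
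$H^1({\mathcal V})=0$.

For $k\geq0$ we set
$$\pi_k(y)=\prod_{j=1}^m\ \prod_{0\leq i<a_j-k}(y-y_j-\hbar i),$$
and we let $\Lambda^0_\hbar\subset V$ be the space of finite sums
$\sum_{k\geq0}z^kp_k(y)$ with $\deg p_k<n$ and $\pi_k\,|\,p_k$. Conditions of
this form are used for Fuchsian equations in \cite{oshima}. For $\hbar=0$ they
express vanishing to order $a_j$ at each $(0,y_j)$, so $\Lambda_0^0$ is the
space of sections of ${\mathcal V}$ over $z\neq\infty$. The stalk of
${\mathcal V}$ at $\infty$ is contained in $\Lambda^\infty_0$, because of the
conditions along the curves $D_I$. The vanishing of $H^1({\mathcal V})$ thus
shows that $\Lambda_0^0+\Lambda_0^\infty$ contains all elements of $V$ with
coefficients in $\C(z)$.

For $N$ large and independent of $\hbar$, the space
$\Lambda^0_\hbar+\Lambda^\infty_\hbar$ contains the space $V_N$ of all elements
of $V$ with coefficients in $z^N\C[z]+z^{-N}\C[[z^{-1}]]$. The quotient $V/V_N$
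is finite dimensional, and by the previous paragraph it is spanned by finitely
many elements of $\Lambda_0^0\cup\Lambda_0^\infty$. These elements extend to
polynomial families in $\Lambda^0_\hbar$ or in $\Lambda^\infty_\hbar$, by
definition in the first case and by Lemma \ref{lem:lift} in the second.
Therefore $\Lambda^0_\hbar+\Lambda^\infty_\hbar=V$ for all but finitely many
$\hbar$. We choose such an $\hbar$ real and positive. Decomposing
$P^\infty_\hbar-\pi_0\in V$ we obtain an operator
$$P\in(\pi_0+\Lambda^0_\hbar)\cap(P_\hbar^\infty+\Lambda_\hbar^\infty).$$

This operator is monic in $y$ with coefficients in $\C[z]$. So it is singular
only at $0$ and $\infty$, and it is Fuchsian at $0$. By Lemma \ref{lem:class}
its irregular class is $\hbar^{-1}A$. Let $s_j=y_j/\hbar$. No two of these
numbers differ by an integer. We write $P=\sum z^kp_k(y)$, so that $p_0=\pi_0$
and $Pz^s=\sum_kp_k(\hbar s)z^{s+k}$. Then $Pz^{s_j+i}\in z^{s_j+a_j}\C[z]$ for
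$0\leq i<a_j$, and $P$ is bijective on $z^{s_j+a_j}\C[[z]]$. Hence $P\varphi=0$
has $a_j$ independent solutions in $z^{s_j}\C[[z]]$, and they converge because
$0$ is a Fuchsian point. The monodromy is thus semisimple, with distinct
eigenvalues $\exp(2\pi\sqrt{-1}s_j)$ of multiplicities $a_j$. We conclude by
Proposition \ref{prop:sheets}.\epf

\section{The existence criterion}\label{sec:criterion}

A pair $(I,b)$ will be called \emph{elementary} if $I$ is a circle,
$b\cdot b=\Irr(I,I)+1$, and $(I,b)$ is realizable. We first show that such pairs
account for all curves on which an effective divisor $\Gamma(A,a)$ is negative.
We will repeatedly use that the sum of two distinct $(-1)$-curves which meet is
nef.

\begin{lemma}\label{lem:negative}
Let $(A,a)$ be a pair of rank $n$ whose circles lie on $Y$, and assume that
$\Gamma=\Gamma(A,a)$ is equivalent to an effective divisor. Let $\NN$ be the set
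of irreducible curves $Z$ with $\varepsilon_Z:=-\Gamma\cdot Z>0$.
\begin{enumerate}
\item The curves in $\NN$ are pairwise disjoint $(-1)$-curves. Each of them is
equivalent to $\Gamma(I,b)$ for an elementary pair with $I\in\TT(A)$.
\item For such a curve $Z$, either $e_I<n$ or $\Gamma\sim Z$.
\item Every member of $|\Gamma|$ contains $\sum_{Z\in\NN}\varepsilon_ZZ$. The
divisor $\Gamma'=\Gamma-\sum_{Z\in\NN}\varepsilon_ZZ$ has non-negative degree on
every irreducible curve not contained in $D$.
\end{enumerate}
\end{lemma}
\pf Let $Z\in\NN$. It is a component of every member of $|\Gamma|$, and $Z^2<0$.
By Lemma \ref{lem:numbers}, it is neither vertical nor contained in $D$. So it
meets the fiber $z=\infty$, and $Z\cdot D\geq1$. Adjunction gives
$Z^2-Z\cdot D\geq-2$, whence $Z$ is a $(-1)$-curve and $Z\cdot D=1$. The only
component of $D$ that meets $Z$ is then some $D_I$, and $Z\sim\Gamma(I,b)$ by
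Lemma \ref{lem:numbers}. The pair $(I,b)$ is elementary by Proposition
\ref{prop:quantization}. Two curves in $\NN$ cannot meet, since $\Gamma$ is
negative on their sum.

Suppose that $I\notin\TT(A)$. Let $\eta\in I$ and let $r$ be the lowest degree
of a term in $\eta$. Then $\delta(\eta,\eta')\geq r$ for all $\eta'\in A$. Let
$I'$ be the circle of $\eta+tz^r$, for a general $t\in\C$. We have $e_{I'}=e_I$,
and $\deg(\eta+tz^r-x)=\max(r,\deg(\eta-x))$ for any given $x\in\overline K$.
Hence
$$d_\Theta(I')\geq d_\Theta(I),\qquad\Irr(A,I')=\Irr(A,I),\qquad
\Irr(I,I')>\Irr(I,I).$$
So $\Gamma(I',b)$ is equivalent to $Z$ plus an effective combination of the
curves $\Theta$. Its degree on each $\Theta$ is non-negative, and its degree on
$Z$ is an integer greater than $-1$. Thus it is nef. But
$\Gamma\cdot\Gamma(I',b)=\Gamma\cdot Z<0$, a contradiction. This proves 1.

Write $\Gamma\sim Z+R$ with $R$ effective. Then $R\cdot F=n-e_I\geq0$. If
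equality holds, $R$ is vertical, so $\Gamma\cdot R\geq0$ and
$0\leq Z\cdot R=\Gamma\cdot Z+1\leq0$. Therefore $R^2\geq0$, and by Zariski's
lemma $R$ is a non-negative rational combination of whole fibers. As
$Z\cdot R=0$ we get $R=0$, which proves 2.

If $Z$ has multiplicity $k$ in a member of $|\Gamma|$, then
$\Gamma\cdot Z\geq-k$. Hence $\Gamma'$ is equivalent to an effective divisor,
and by 1 it has degree zero on the curves in $\NN$. Let $Z'\not\subset D$ be
irreducible with $\Gamma'\cdot Z'<0$. Then $Z'\notin\NN$, so $Z'$ meets some
$Z\in\NN$. Also $(Z')^2<0$, so $Z'$ is one of the $E_j$ or it is not vertical.
In both cases it is a $(-1)$-curve, by the argument above. Then $\Gamma'$ is
negative on the nef divisor $Z+Z'$, which is impossible.\epf

\begin{proposition}\label{prop:free}
A pair $(A,a)$ whose circles lie on $Y$ is realizable if and only if
$\Gamma(A,a)$ is free.
\end{proposition}
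\pf One implication is Proposition \ref{prop:quantization}. Let $M$ realize
$(A,a)$. Its composition factors realize pairs which add up to $(A,a)$, so we
may assume that $M$ is irreducible. Let $\Gamma=\Gamma(A,a)$. Lemma
\ref{lem:index} with $M'=M$ gives $\Gamma^2\geq-1$. Then
$h^0(\Gamma)\geq1+(\Gamma^2+\nu(A))/2\geq1$ by Riemann--Roch. If $\Gamma$ is nef
we apply Lemma \ref{lem:nef}. Otherwise, Lemma \ref{lem:negative} provides a
curve $Z\not\subset D$ and an elementary pair $(I,b)$ with $Z\sim\Gamma(I,b)$
and $a\cdot b>\Irr(A,I)$. By Proposition \ref{prop:sheets} this pair is realized
by a connection $M'$ with the same $t_1,\ldots,t_m$ as $M$. Lemma
\ref{lem:index} gives a nonzero morphism $M'\to M$. As $I$ is a single circle,
$M'$ is irreducible. Hence $M'\simeq M$ and $\Gamma\sim Z$.\epf

We are now in a position to describe $\Mon(A)$.

\begin{theorem}\label{thm:main}
Let $A=\sum n_II$ be an irregular class of rank $n$, let $g\in GL_n(\C)$ and let
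$a=(a_1,\ldots,a_m)=\lambda(g)^*$. For each elementary pair $(I,b)$, with
$b\in{\mathbb Z}^m_{\geq0}$, such that $I\in\TT(A)$ and $e_I<n$, put
$$\varepsilon(I,b):=\max\bigl(0,\ a\cdot b-\Irr(A,I)\bigr).$$
Then $g\in\Mon(A)$ if and only if
\begin{equation}\label{eq:linear}
\sum_b\varepsilon(I,b)\leq n_I\quad
\mbox{ for every }I\in\TT(A)\mbox{ with }e_I<n,
\end{equation}
and
\begin{equation}\label{eq:quadratic}
a\cdot a\leq\Irr(A,A)+\nu(A)
+\sum_{I,b}\varepsilon(I,b)\bigl(\varepsilon(I,b)-1\bigr).
\end{equation}
\end{theorem}

All sums are finite. Since $e_I<n$, the elementary pairs that occur are
determined by the theorem in smaller rank. If $A$ is toral, then
\eqref{eq:linear} forces the last sum in \eqref{eq:quadratic} to vanish.

\bigskip

\pf Let $Y$ be a model on which all circles in $\TT(A)$ lie, and let
$\Gamma=\Gamma(A,a)$. By Propositions \ref{prop:sheets} and \ref{prop:free}, we
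have to show that $\Gamma$ is free if and only if \eqref{eq:linear} and
\eqref{eq:quadratic} hold.

For each pair $(I,b)$ in the statement, $\Gamma(I,b)$ is equivalent to an
effective divisor $Z_{I,b}$ with no component in $D$, by Proposition
\ref{prop:free}. By Lemma \ref{lem:numbers} each of its components meets $D$,
while $Z_{I,b}\cdot D=1$. So $Z_{I,b}$ is an integral curve, of
self-intersection $-1$, and distinct pairs give distinct curves. Abbreviating
$\varepsilon=\varepsilon(I,b)=\max(0,-\Gamma\cdot Z_{I,b})$, we set
$\Gamma''=\Gamma-\sum\varepsilon Z_{I,b}$. Condition \eqref{eq:linear} says that
$\Gamma''$ has non-negative degree on all components of $D$. Moreover,
\begin{equation}\label{eq:RR}
\Gamma''\cdot(\Gamma''+D)\geq\Irr(A,A)-a\cdot a+\nu(A)
+\sum\varepsilon(\varepsilon-1),
\end{equation}
with equality if the curves with $\varepsilon>0$ are pairwise disjoint.

Assume that \eqref{eq:linear} and \eqref{eq:quadratic} hold. Then
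$\Gamma''\cdot F\geq0$, so $h^2(\Gamma'')=0$. By \eqref{eq:RR} and
Riemann--Roch, $\Gamma''$ is equivalent to an effective divisor, and so is
$\Gamma$. We apply Lemma \ref{lem:negative}. If $\Gamma$ is equivalent to a
curve in $\NN$, it is free. Otherwise $\NN$ consists exactly of the curves
$Z_{I,b}$ with $\varepsilon>0$, so $\Gamma''\sim\Gamma'$ is nef. In particular
its degree on each $E_j$ and each $D_I$ is non-negative, so it is equivalent to
zero or to the divisor of a pair. By Lemma \ref{lem:nef} it is free, hence
$\Gamma$ is free.

Conversely, let $\Gamma$ be free. If it is equivalent to a curve in $\NN$, then
all $\varepsilon$ vanish, $\Gamma^2=-1$ and $\nu(A)=1$, and both conditions
hold. Otherwise $\Gamma''\sim\Gamma'$ as before. By Lemma \ref{lem:negative}
this divisor is free, which gives \eqref{eq:linear}, and it is therefore nef. So
$\Gamma''\cdot(\Gamma''+D)\geq0$. The curves in $\NN$ are disjoint, so
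\eqref{eq:RR} is an equality and \eqref{eq:quadratic} follows.\epf

\begin{remark}\label{rem:circle}{\rm
If $A$ is a single circle, every connection with irregular class $A$ is
irreducible, and its formal isomorphism class is determined by $A$ and by the
determinant of the monodromy. In this case Theorem \ref{thm:main} solves the
problem with the whole formal type prescribed. For example, let $A$ be the
circle of $z^{d/n}$, with $n>1$ and $d$ prime to $n$. The conditions are
$a_1\leq d$ and $a\cdot a\leq d(n-1)+1$. If $s$ is the remainder of $n$ modulo
$d$, the first one gives $a\cdot a\leq dn-s(d-s)\leq dn-(d-1)$, so it implies
the second. This is the criterion in \cite{KLMNS}.}
\end{remark}

\begin{remark}{\rm
Suppose that irregular classes $A_1,\ldots,A_k$ are prescribed at $k\geq1$
points of $\PP^1$, and regular singularities with monodromy in
$C_1,\ldots,C_l$ at $l$ further points. By gluing germs to a local system, a
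connection exists if and only if
$1\in\Mon(A_1)\cdots\Mon(A_k)C_1\cdots C_l$. The sets $\Mon(A_i)$ are open,
dense and stable under inversion. Hence a connection always exists if $k\geq2$.
If $k=1$, it exists if and only if a general element of $C_1\cdots C_l$
satisfies \eqref{eq:linear} and \eqref{eq:quadratic}.}
\end{remark}

\section{Minimal unipotent monodromy}\label{sec:unipotent}

Following \cite{KW}, we say that an irregular class $A$ is \emph{nice} if there
is a unipotent class $C_A$ such that a unipotent class lies in $\Mon(A)$ exactly
when its closure contains $C_A$. The conjecture in \cite[\S 2.4]{KW} states that
all toral classes are nice. By Proposition \ref{prop:sheets}, a class $A$ is
nice if and only if there is a greatest partition $a$ for which $(A,a)$ is
realizable.

\begin{theorem}\label{thm:nice}
Let $n\geq2$.
\begin{enumerate}
\item All toral irregular classes for $SL_n$ are nice if and only if $n\leq5$.
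\item Let $n=2N$ with $N\geq3$, and let $A_N$ be the circle of
$z^{1/2}+z^{1/(2N)}$. A unipotent matrix $g$ lies in $\Mon(A_N)$ if and only if
${\rm rk}\,(g-1)^2\geq N-1$. There are exactly $\lfloor(N+1)/2\rfloor$ minimal
unipotent classes in $\Mon(A_N)$.
\end{enumerate}
\end{theorem}
\pf We distinguish three cases.

\subsection{The case $n\leq5$}

The dominance order on partitions of $n$ is total, so every irregular class is
nice.

\subsection{The case $n=2N\geq6$}

The exponents in $A=A_N$ are $\zeta^Nz^{1/2}+\zeta z^{1/(2N)}$, for
$\zeta^{2N}=1$. They are distinct and their sum is zero, so $A$ is a toral class
for $SL_n$. The circles in $\TT(A)$ of cardinality less than $n$ are $O=\{0\}$
and $J=\{\pm z^{1/2}\}$. We have
$$\Irr(A,O)=N,\qquad\Irr(A,J)=N+1,\qquad\Irr(A,A)=N^2+N-1.$$
The pair $(O,b)$ is elementary when $b$ is a standard basis vector, and $(J,b)$
is elementary when $b$ is a sum of two distinct standard basis vectors. These
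pairs are realizable because each $\Omega_\mu$ contains all regular elements. By
Theorem \ref{thm:main}, for a partition $a$ of $2N$ the pair $(A,a)$ is
realizable if and only if
$$a_1\leq N,\qquad a_1+a_2\leq N+1,\qquad a\cdot a\leq N^2+N.$$
Assume the second condition and put $k=a_2$. Then $1\leq k\leq(N+1)/2$, so the
first condition holds. So does the third, because
\begin{align*}
a\cdot a&\leq a_1^2+k(2N-a_1)\leq(N+1-k)^2+k(N-1+k)\\
&=N^2+N-(k-1)(N+1-2k).
\end{align*}
For unipotent $g$ and $a=\lambda(g)^*$ we have $a_1+a_2=\dim\ker(g-1)^2$, and
the rank condition follows.

For $1\leq k\leq(N+1)/2$, let $a^{(k)}$ be the partition of $2N$ with first part
$N+1-k$, followed by as many parts $k$ as possible and by the remainder. It
satisfies the second condition, and it dominates every solution $a$ with
$a_2=k$. Since $k\leq N-1$, the sum of its first three parts is $N+1+k$. This
sum increases with $k$ while the first part decreases, so the partitions
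$a^{(k)}$ are pairwise incomparable. Their transposes are thus the minimal
Jordan types, which proves 2. In particular $A_N$ is not nice. For $N=3$ the
minimal types are $(4,1,1)$ and $(3,3)$.

\subsection{The case $n=2N+1\geq7$}

Let $A=A_N+O$, a toral class for $SL_n$. By the previous case, $A_N$ is
realizable with the partitions $(N,1^N)$ and $(N-1,2,2,1^{N-3})$. Adding a
regular connection of rank one, we see that $A$ is realizable with $(N+1,1^N)$
and $(N,2,2,1^{N-3})$. A partition $a$ dominating both has $a_1\geq N+1$ and
$a_1+a_2+a_3\geq N+4$. If $(A,a)$ were realizable, then \eqref{eq:linear} for
the circle $J$ would give $a_1+a_2\leq\Irr(A,J)=N+2$. Hence
$a_3\leq a_2\leq1$ and $a_1+a_2+a_3\leq N+3$, a contradiction. So $A$ is not
nice.\epf

\end{document}
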